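\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\wt}{\widetilde}
\newcommand{\cj}{\overline}
\newcommand{\noi}{\noindent}
\renewcommand{\Re}{\operatorname{Re}}
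\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title[White noise KdV from anharmonic chains]
{The KdV equation with white noise data as the scaling limit of anharmonic chains in thermal equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Fermi-Pasta-Ulam-Tsingou chain with a general anharmonic potential, started from its Gibbs measure at a small temperature $\theta$. We prove that, at the length scale $\theta^{-1/3}$ and the time scale $\theta^{-1}$, its two sound modes converge to solutions of the Korteweg-de Vries equation (KdV) with independent white noise initial data. There is no upper bound on the number of particles, so the result includes the thermodynamic limit, where KdV is posed on the real line. The chain is deterministic and need not be integrable. The main ingredient is a uniqueness theorem for solutions of KdV with white noise marginals. We prove it by showing that every such solution is a limit of iterated Darboux transformations of its initial data.
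\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Our goal in this paper is to derive the Korteweg-de Vries equation (KdV):
\begin{equation}\label{KdV}
\dt q+\dx^3q=6q\dx q
\end{equation}
with white noise initial data from Newton's equations for a chain of particles in thermal equilibrium.

We consider the Fermi-Pasta-Ulam-Tsingou (FPUT) chain on a ring of $N$ sites:
\begin{equation}\label{FPU}
\frac{dr_j}{d\tau}=p_{j+1}-p_j,\qquad \frac{dp_j}{d\tau}=V'(r_j)-V'(r_{j-1}),\qquad j\in\Z/N\Z .
\end{equation}
Here, $p_j$ is the momentum of the $j$th particle and $r_j$ is the stretch of the $j$th spring. We assume that $V\in C^4(\R)$ and that, for some $c,C>0$,
\begin{equation}\label{V}
\begin{gathered}
V(0)=V'(0)=0,\qquad V''(0)=1,\qquad \gamma:=-V'''(0)\ne0,\\
V(r)\ge c\min(r^2,|r|),\qquad |V'(r)|\le Ce^{CV(r)}.
\end{gathered}
\end{equation}
Examples are $V(r)=\frac12r^2+\frac a3r^3+\frac b4r^4$ with $a\neq0$ and $b>\frac29a^2$, and the Toda potential $V(r)=e^{-r}-1+r$. The flow of \eqref{FPU} is global and preserves the Gibbs measure at temperature $\theta>0$:
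\begin{equation}\label{Gibbs}
Z^{-1}\prod_{j}\exp\Big(-\frac1\theta\Big(\frac{p_j^2}2+V(r_j)\Big)\Big)dr_j\,dp_j .
\end{equation}

Let us first recall what is known for KdV with white noise data. On the circle, Kappeler and Topalov \cite{KT} proved global well-posedness in $H^s$ for $s\ge-1$. Quastel and Valk\'o \cite{QV} showed that this flow preserves the white noise; see also \cite{Oh}. Killip, Murphy, and Vi\c{s}an \cite{KMV} constructed an invariant white noise dynamics on the real line. Oh, Quastel, and Sosoe \cite{OQS} constructed global solutions on the circle in the presence of a space-time white noise forcing, using the explicit law of the solution at each time in place of a conservation law. These works leave open whether white noise solutions of KdV describe a mechanical system.

The connection between \eqref{FPU} and KdV goes back to Zabusky and Kruskal \cite{ZK}. It was justified for smooth long waves by Schneider and Wayne \cite{SW} and by Bambusi and Ponno \cite{BP}, and later for rougher waves in Sobolev spaces; see, for example, \cite{HKY,KY}. Thermal data are of a different nature. Almost all of their energy is carried by lattice-scale modes, for which the long wave expansion fails, and they do not decay in space. For such data, Grava, Maspero, Mazzuca, and Ponno \cite{GMMP} showed that the Toda integrals are almost conserved for times $\theta^{-1+}$, uniformly in $N$. For the integrable Toda lattice, a KdV limit was predicted in \cite{Sai,MQR}, and its justification in thermal equilibrium was recently posed as an open problem by Aggarwal and Nicoletti \cite[Section 1.3]{AN}. We solve this problem for every potential satisfying \eqref{V}.

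\medskip

We begin with the limiting dynamics. Let $\W$ be the space of distributions $q=\dx Q$ on $\R$, where $Q$ is real-valued and continuous with $Q(0)=0$. We endow $\W$ with the topology of locally uniform convergence of $Q$. For $0<L<\infty$, let $\mu_L$ be the law on $\W$ of the $L$-periodic white noise, for which $Q$ is a standard Brownian motion on $[0,L]$. Let $\mu_\infty$ be the law of the white noise on $\R$. We write $\C_\pm=\{\pm\Im z>0\}$ and $\R_+=[0,\infty)$.

The square of a white noise is not defined, so we formulate \eqref{KdV} through the Miura transformation \cite{Miura} with a complex parameter. Set
\begin{equation}\label{Mz}
\M_z(m)=\dt m+\dx^3m-\dx(2m^3+6zm).
\end{equation}
For smooth $m$ and $q=\dx m+m^2+z$, we have
\begin{equation}\label{Miura}
\dt q+\dx^3q-6q\dx q=(\dx+2m)\M_z(m).
\end{equation}

\begin{definition}\label{DEF:1}
A path $q\in C(\R_+;\W)$ is a \emph{Miura solution} of \eqref{KdV} if, for every $z\in\C_+$, there is a continuous function $m:\R_+\times\R\to\C_-$ such that
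\begin{equation}\label{sol}
\dx m+m^2+z=q\qquad\text{and}\qquad \M_z(m)=0
\end{equation}
in the sense of distributions. A \emph{white noise solution} of period $L\in(0,\infty]$ is a random Miura solution such that $\Law(q(t))=\mu_L$ for every $t\ge0$.
\end{definition}

\begin{theorem}\label{THM:1}
Let $L\in(0,\infty]$.

\smallskip\noi
\textup{(i)} A white noise solution of period $L$ exists. Moreover, there are measurable maps $\Phi_t=\Phi_t^L:\W\to\W$ such that every white noise solution of period $L$ satisfies $q(t)=\Phi_t(q(0))$ almost surely, for each $t\ge0$.

\smallskip\noi
\textup{(ii)} Let $q_\dl$ be the spatial mollification of this solution at scale $\dl$. Then, as $\dl\to0$, $3\dx(q_\dl^2)$ converges to $\dt q+\dx^3q$ in probability, when tested against any function in $C_c^\infty((0,\infty)\times\R)$.

\smallskip\noi
\textup{(iii)} For $L<\infty$, this solution is the one given by the Kappeler-Topalov flow. As $L\to\infty$, it converges in law in $C(\R_+;\W)$ to the solution with $L=\infty$.
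\end{theorem}

We now return to the chain. At wavelength $\eps^{-1}$, dispersion has relative size $\eps^2$, while thermal fluctuations have amplitude $(\theta\eps)^{1/2}$. The two balance when $\theta\sim\eps^3$. We thus set
\[
\eps=(2\gamma^2\theta)^{\frac13},\qquad \tau=24\eps^{-3}t,\qquad j=\lfloor\tau+\eps^{-1}x\rfloor,
\]
and define the right-moving and left-moving sound modes by
\begin{equation}\label{qpm}
q_+^\eps(t,x)=\frac{\gamma}{\eps^2}(r_j-p_{j+1})(\tau),\qquad
q_-^\eps(t,x)=\frac{\gamma}{\eps^2}(r_{-j-1}+p_{-j-1})(\tau).
\end{equation}
Each mode is observed in its own moving frame, and the second one is reflected in space. We denote by $\langle\xi\rangle$ the mean of an $L$-periodic distribution $\xi$, with the convention $\langle\xi\rangle=0$ when $L=\infty$. The following theorem is our main result.

\begin{theorem}\label{THM:2}
Let $V$ satisfy \eqref{V}, and start \eqref{FPU} from the Gibbs measure \eqref{Gibbs}. Suppose that $\theta\to0$ and $\eps N\to L\in(0,\infty]$. Then, $(q_+^\eps,q_-^\eps)$ converges in law in $C(\R_+;\W)^2$ to
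\begin{equation}\label{limit}
q_\pm(t,x)=(\Phi_t\xi_\pm)\big(x+6\langle\xi_\mp\rangle t\big),
\end{equation}
where $\xi_+$ and $\xi_-$ are independent with law $\mu_L$. In particular, for $L=\infty$, the two sound modes converge to two independent white noise solutions of KdV on the real line.
\end{theorem}

The limit does not depend on $V$. The translation in \eqref{limit} appears because the mean stretch of a finite ring is random and changes the speed of sound. The result extends to some states out of equilibrium.

\begin{corollary}\label{COR:1}
In Theorem \ref{THM:2}, replace the initial law by one whose density with respect to \eqref{Gibbs} is bounded in $L^2$, uniformly in $\eps$. Suppose that $(q_+^\eps(0),q_-^\eps(0))$ converges in law to some $(\xi_+,\xi_-)$. Then, $(q_+^\eps,q_-^\eps)$ converges in law to \eqref{limit}.
\end{corollary}

For example, one may add a deterministic wave $\eps^2W(\eps j)$ to the thermal momenta, where $W$ is continuous and compactly supported within one period. Compare \cite[Corollary 1.3]{OQS}.

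\subsection{Outline of the proof}

We prove tightness, show that the limit points are white noise solutions, and apply Theorem \ref{THM:1}\,(i). This scheme is familiar from the weak universality of the KPZ equation \cite{GJ,GP}; see also \cite{KOVW} for a dispersive lattice limit. Unlike in \cite{GJ,GP}, there is no noise or dissipation to exploit. As in \cite{OQS}, the a priori bounds come from knowing the law at each fixed time.

\medskip\noi
$\bullet$ {\bf Uniqueness.}
In Section \ref{SEC:3}, we consider a real Darboux transformation associated with a pair $z,\cj z$ of complex energies. We show that it preserves $\mu_L$, and that it maps white noise solutions to white noise solutions. For large $z$, after a translation, it gives a map $\TT_h$ which approximates a KdV step of length $h$ with an error $o(h)$. A telescoping sum then gives the following formula.

\begin{proposition}\label{PROP:uniq}
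Let $q$ be a white noise solution of period $L\in(0,\infty]$, and let $t>0$. Then,
\[
q(t)=\lim_{n\to\infty}(\TT_{t/n})^n\,q(0)
\]
in probability in $\W$, where $\TT_h$ is the map defined in \eqref{Th}.
\end{proposition}

No stability estimate is needed, since every term of the telescoping sum is a one-step error for some white noise solution. This is a discrete version of the method of commuting flows of Killip and Vi\c{s}an \cite{KV,KMV}. The algebra of Darboux transformations is classical \cite{Crum,WE}, and so is their interpretation as discrete time steps \cite{Miwa,McK}. The invariance of $\mu_L$ is a theorem of Burke type, which we prove by reversibility as in \cite{OY}; see \cite{CST} for related transformations in discrete integrable systems.

\medskip\noi
$\bullet$ {\bf Identification of the limit.}
Following \cite{FFM,BCP,GMMP}, we view \eqref{FPU} as a perturbation of the Toda lattice. Near an edge of its spectrum, the Toda Lax matrix approximates a Schr\"odinger operator; see \cite{BKP} for smooth data. In Section \ref{SEC:5}, we show that its Weyl function at a complex energy near the edge satisfies an approximate version of \eqref{sol}. The non-integrable part of the force contributes an error of size $\eps^{1/2}$. The interaction of the two sound modes is of order one at each fixed time, and we remove it in Section \ref{SEC:6} by averaging in time.

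\medskip

We end the introduction with three remarks.

\begin{remark}
When $L=\infty$, Theorem \ref{THM:2} allows $N$ to grow arbitrarily fast. By a diagonal argument, it thus applies to any infinite chain obtained as a local limit in law of the rings as $N\to\infty$ at fixed temperature.
\end{remark}

\begin{remark}
Our construction on the line is independent of \cite{KMV}. The solutions in \cite{KMV} satisfy an evolution equation for the reciprocal of the diagonal Green's function \cite[Corollary 7.4]{KMV}. This reciprocal is the difference of the two Weyl functions, and Lemma \ref{LEM:back} with $w=z$ relates that formulation to ours. We do not need a comparison of the two constructions and do not carry it out.
\end{remark}

\begin{remark}
Theorem \ref{THM:2} concerns times $\tau=O(\theta^{-1})$ and gives no rate of convergence. We also do not derive the forced equation of \cite{OQS}. A forcing term does not commute with Darboux transformations, so that problem needs another uniqueness argument.
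\end{remark}

\noi
{\bf Notation.}
For functions of $x$, a prime denotes $\dx$. We write $z=\lambda+i\eta$ and $m=\alpha+i\beta$. For a random variable $Z$, we write $Z=\OO(a)$ if $\|Z\|_{L^k(\Omega)}\le C_ka$ for every finite $k$. The symbol $O(a)$ denotes a pathwise bound. Mollifications are taken with a fixed kernel in $C_c^\infty(\R)$ of integral one.

\section{Weyl functions and the Miura formulation}\label{SEC:2}

\subsection{The Riccati equation}

Let $q=Q'\in\W$ and $z\in\C_+$. We consider continuous solutions of
\begin{equation}\label{Ric}
m'+m^2+z=q .
\end{equation}
This is an ordinary differential equation with continuous coefficients for $m-Q$. The imaginary part of $m$ is $C^1$, with
\begin{equation}\label{beta}
\beta'=-\eta-2\alpha\beta .
\end{equation}
The solutions of \eqref{Ric} are the logarithmic derivatives of the non-vanishing $C^1$ solutions of $\psi''=(q-z)\psi$, where $q\psi:=(Q\psi)'-Q\psi'$. Every solution of this linear equation satisfies
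\begin{equation}\label{Wr}
\big(\Im(\cj\psi\psi')\big)'=-\eta|\psi|^2 .
\end{equation}
Hence, a solution of \eqref{Ric} starting in $\C_-$ exists for all larger $x$ and stays in $\C_-$. The following local bound is proved in Appendix \ref{SEC:A}.

\begin{lemma}\label{LEM:loc}
Let $0<\ell_0\le1$, and let $m$ solve \eqref{Ric} on $[x-\ell_0,x]$ with $\Im m\le0$. Then,
\[
|m(x)|+|\Im m(x)|^{-1}\le C\big(1+\osc_{[x-\ell_0,x]}Q\big)^3,
\]
where $C$ depends only on $\ell_0$ and, locally uniformly, on $z\in\C_+$.
\end{lemma}

By solving \eqref{Ric} with $m(-n)=-i$ and passing to a subsequence, we obtain a solution $m:\R\to\C_-$. Let $\W_0$ be the set of $q\in\W$ such that
\[
\liminf_{x\to-\infty}\osc_{[x-2,x]}Q<\infty .
\]
Clearly, $\mu_L(\W_0)=1$. Let $q\in\W_0$, let $m_1,m_2:\R\to\C_-$ solve \eqref{Ric} with parameters $z_1,z_2\in\C_+$, and set $\psi_i=\exp\int_0^xm_i$. By \eqref{Wr}, we have $\psi_i\in L^2(-\infty,0)$. By Lemma \ref{LEM:loc}, there is thus a sequence $x_k\to-\infty$ such that
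\begin{equation}\label{seq}
\psi_i(x_k)\to0\quad\text{and}\quad m_i(x_k)\text{ stays in a compact subset of }\C_-,\qquad i=1,2.
\end{equation}
If $z_1=z_2$, the Wronskian $\psi_1\psi_2(m_1-m_2)$ is constant, and \eqref{seq} gives $m_1=m_2$. We call this unique solution the \emph{Weyl function} and denote it by $m_z=m_z(\,\cdot\,;q)$. By compactness and uniqueness, $q\mapsto m_z$ is continuous from $\W_0$ to $C(\R)$. Under $\mu_L$, Lemma \ref{LEM:loc} gives
\begin{equation}\label{mom}
\sup_{x\in I}|m_z(x)|=\OO(1)
\end{equation}
for every bounded interval $I$.

\subsection{Basic properties of solutions}

\begin{lemma}\label{LEM:closed}
The set of $(q,z)\in C(\R_+;\W)\times\C_+$ for which \eqref{sol} has a continuous solution $m:\R_+\times\R\to\C_-$ is closed.
\end{lemma}

\begin{proof}
Along a convergent sequence $(q_n,z_n)$, the functions $m_n$ are locally bounded by Lemma \ref{LEM:loc}, and equicontinuous in $x$ by \eqref{Ric}. Since $\M_{z_n}(m_n)=0$, their spatial mollifications at any fixed scale are locally Lipschitz in $t$, uniformly in $n$. Hence, a subsequence converges locally uniformly to a solution of \eqref{sol}. The limit takes values in $\C_-$ by Lemma \ref{LEM:loc}.
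\end{proof}

For a white noise solution and a fixed $t$, the function $m(t,\cdot)$ in \eqref{sol} is almost surely the Weyl function of $q(t)$. By continuity, $m$ is almost surely unique, and we again denote it by $m_z$.

\begin{lemma}\label{LEM:Hol}
For every white noise solution and all $|x-x'|,|t-s|\le1$, we have
\[
m_z(t,x)-m_z(s,x')=\OO\big(|x-x'|^{\frac12}+|t-s|^{\frac17}\big).
\]
The constants depend only on $z$ and on a lower bound for $L$.
\end{lemma}

\begin{proof}
The bound in $x$ follows from \eqref{Ric} and \eqref{mom}. Thus, the mollification of $m_z$ at scale $\dl$ differs from $m_z$ by $\OO(\dl^{1/2})$. By \eqref{sol}, its time derivative is $\OO(\dl^{-3})$. We take $\dl=|t-s|^{2/7}$.
\end{proof}

\subsection{The B\"acklund transformation for continuous functions}

Let $z,w\in\C$, and let $a,b$ be continuous complex-valued functions such that
\begin{equation}\label{ab}
a'+a^2+z=b'+b^2+w\qquad\text{and}\qquad d:=a-b\ \text{ never vanishes}.
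\end{equation}
With $c=w-z$, this says that $d'=c-d(a+b)$. In particular, $d'$ is continuous. Define
\begin{equation}\label{btilde}
\wt b=\frac cd-a=b+\frac{d'}d .
\end{equation}
The function $e=c/d$ satisfies $e'=-e^2+2ae-c$, and hence
\begin{equation}\label{newpot}
\wt b'+\wt b^2+w=-a'+a^2+z .
\end{equation}
The extra derivative carried by $d$ is enough to transform the time evolution as well.

\begin{lemma}\label{LEM:back}
Let $a,b\in C(\R_+\times\R)$ satisfy \eqref{ab} and $\M_z(a)=\M_w(b)$. Then,
\[
\M_z(a)=\M_w(b)=\M_w(\wt b)=0 .
\]
\end{lemma}

\begin{proof}
Let $e=c/d$, $g=d'/d$, and $\Lambda=3(z+w)$. Since $a+b=e-g$, we have
\begin{equation}\label{lin}
2a=d+e-g,\qquad 2b=-d+e-g,\qquad 2\wt b=-d+e+g .
\end{equation}
Using \eqref{lin} and $de=c$, we rewrite the hypothesis as
\begin{equation}\label{eqd}
(\dt+\dx^3)d=H',\qquad H=\tfrac32dg^2+\tfrac12d^3-\tfrac32de^2+\Lambda d .
\end{equation}
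Let $G$ be holomorphic on a disc containing the values of $d$ on a small rectangle, and write $G_k=G^{(k)}(d)$. We claim that, on this rectangle,
\begin{equation}\label{chain}
(\dt+\dx^3)G(d)=\big(\tfrac32G_2(d')^2+G_1H\big)'-\tfrac12G_3(d')^3-G_2d'H .
\end{equation}
Indeed, the spatial mollifications $d_\dl$ and $H_\dl$ satisfy $(\dt+\dx^3)d_\dl=H_\dl'$ classically, and for them \eqref{chain} is the chain rule. We may let $\dl\to0$, since $d$, $d'$, and $H$ are continuous.

We apply \eqref{chain} with $G(d)=c/d$ and with a branch of $G(d)=\log d$, and differentiate the second identity in $x$. Since $d'=dg$ and $e'=-eg$, we obtain
\begin{align}
(\dt+\dx^3)e&=\big(\tfrac32eg^2+\tfrac12e^3-\tfrac32ed^2+\Lambda e\big)',\label{eqe}\\
(\dt+\dx^3)g&=\big(\tfrac12g^3+\tfrac32(d^2+e^2)g+\Lambda g\big)'.\label{eqg}
\end{align}
Let $2n=\sigma_1d+e+\sigma_2g$ with $\sigma_1,\sigma_2\in\{\pm1\}$. The corresponding combination of \eqref{eqd}, \eqref{eqe}, and \eqref{eqg} is
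\[
(\dt+\dx^3)n=\big(2n^3+3(z+w-\sigma_1c)n\big)'.
\]
This is $\M_z(n)=0$ for $\sigma_1=1$ and $\M_w(n)=0$ for $\sigma_1=-1$. We conclude by \eqref{lin}.
\end{proof}

\section{Darboux transformations and their distributions}\label{SEC:3}

Fix $z\in\C_+$. For $q\in\W_0$, we define
\begin{equation}\label{Bz}
\B_zq=q-2y',\qquad y=-\frac{\eta}{\Im m_z}>0 .
\end{equation}
This map is the composition of two steps of the form \eqref{btilde}. For $w\in\C_+$, set
\begin{equation}\label{two}
n_w=\frac{w-\cj z}{\cj{m_z}-m_w}-\cj{m_z},\qquad\quad
\wt m_w=\frac{w-z}{n_z-n_w}-n_z\quad(w\ne z).
\end{equation}
The first denominator lies in $\C_+$, and $n_z=y-\cj{m_z}$. By \eqref{newpot}, we have
\begin{equation}\label{npot}
n_w'+n_w^2+w=q-2\cj{m_z}',\qquad\text{and thus}\qquad -n_z'+n_z^2+z=\B_zq .
\end{equation}

\begin{lemma}\label{LEM:Weyl}
Let $q\in\W_0$ and $w\in\C_+\setminus\{z\}$. Then, $n_z-n_w$ never vanishes, $\wt m_w$ takes values in $\C_-$, and $\wt m_w'+\wt m_w^2+w=\B_zq$.
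\end{lemma}

\begin{proof}
The function $f=(\cj{m_z}-m_w)\exp\int_0^xm_w$ never vanishes, and $f'=n_wf$ by \eqref{btilde}. Set $\psi=(n_z-n_w)f$. From \eqref{npot}, we compute
\[
\psi'=(w-z)f-n_z\psi,\qquad \psi''=(\B_zq-w)\psi .
\]
The first identity shows that $\psi$ and $\psi'$ have no common zero. Both tend to $0$ along the sequence \eqref{seq} for the pair $m_z,m_w$. Since $\B_zq$ is real, \eqref{Wr} gives
\[
-\Im(\cj\psi\psi')(x)=\Im w\int_{-\infty}^x|\psi|^2>0 .
\]
Hence, $\psi$ never vanishes and $\wt m_w=\psi'/\psi\in\C_-$.
\end{proof}

\begin{proposition}\label{PROP:Burke}
The map $\B_z$ preserves $\mu_L$ for every $L\in(0,\infty]$.
\end{proposition}

\begin{proof}
We parametrize $\C_-$ by $(u,v)\in\R^2$, where
\[
m=v+\frac y2-\frac{i\eta}y,\qquad y=e^{2u}.
\]
Let $U(y)=\lambda+\frac14y^2-\eta^2y^{-2}$. Then, \eqref{Ric} and \eqref{Bz} become
\begin{equation}\label{uv}
u'=v,\qquad q=v'+v^2+U(y)+y',\qquad q-2y'=v'+v^2+U(y)-y' .
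\end{equation}
For a path $\Gamma=(u,v)$ on $[0,\ell]$, set $\mathcal R\Gamma(x)=(u,-v)(\ell-x)$. By \eqref{uv}, the potential associated with $\mathcal R\Gamma$ is $(q-2y')(\ell-\cdot)$. Since the white noise is invariant under reflections, it suffices to show that the law of the Weyl function on $[0,\ell]$ is invariant under $\mathcal R$. Here, $\ell$ is arbitrary if $L=\infty$, and $\ell=L$ otherwise.

\medskip\noi
$\bullet$ {\bf Step 1:} \emph{A reversible diffusion.}
When $Q$ is a Brownian motion, \eqref{uv} reads
\[
du=v\,dx,\qquad dv=dQ-b\,dx,\qquad b=v^2+U+2vy .
\]
This diffusion does not explode, by \eqref{Wr}. Set
\[
S(u,v)=u-v^2y-\lambda y-\frac{y^3}{12}-\frac{\eta^2}y .
\]
The function $e^{2S}$ is integrable on $\R^2$. Let $\varrho$ be the probability density proportional to it, and let $\mathbb M$ be the law of the diffusion on $[0,\ell]$ with initial density $\varrho$.

Let $\mathbb M_0$ be the $\sigma$-finite measure under which $\Gamma(0)$ is distributed according to Lebesgue measure, $v$ is a Brownian motion, and $u'=v$. Given the increments of $v$, the map $\Gamma(0)\mapsto\Gamma(\ell)$ preserves area. Hence, $\mathbb M_0$ is invariant under $\mathcal R$. Since $\int_0^\ell b^2dx$ is finite almost everywhere under both measures, Girsanov's theorem \cite[Chapter 7]{LS} gives
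\[
\frac{d\mathbb M}{d\mathbb M_0}=\varrho(\Gamma(0))\exp\Big(-\int_0^\ell b\,dv-\frac12\int_0^\ell b^2dx\Big).
\]
By Ito's formula, we have
\[
-\int_0^\ell b\,dv=-\Big[\frac{v^3}3+Uv+v^2y\Big]_0^\ell+\int_0^\ell\big(v^2\partial_uU+2v^3y+v+y\big)dx .
\]
After we add $-\frac12b^2$ to the last integrand, its odd part in $v$ is $v-2vyU$. This is the derivative of $u-\lambda y-\frac1{12}y^3-\eta^2y^{-1}$. Therefore,
\[
\log\frac{d\mathbb M}{d\mathbb M_0}=\text{const}+S(\Gamma(0))+S(\Gamma(\ell))-\Big[\frac{v^3}3+Uv\Big]_0^\ell+\int_0^\ell A(u,v)\,dx,
\]
where $A$ and $S$ are even in $v$. This expression is invariant under $\mathcal R$, and hence so is $\mathbb M$.

\medskip\noi
$\bullet$ {\bf Step 2:} \emph{The line.}
By Step 1, $\Gamma(\ell)$ has density $\varrho$ for every $\ell$. There is thus a stationary solution on $\R$, driven by a two-sided Brownian motion. It is a global solution of \eqref{Ric} with values in $\C_-$, so it is the Weyl function. This proves the claim for $L=\infty$.

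\medskip\noi
$\bullet$ {\bf Step 3:} \emph{The circle.}
Let $\ell=L<\infty$. Given $Q$, let $\Theta_Q$ be the map $\Gamma(0)\mapsto\Gamma(L)$. In the variable $m$, it is a M\"obius map. By Lemma \ref{LEM:loc}, it sends $\C_-$ into a compact subset of $\C_-$ which depends only on a bound for $\sup_{[0,L]}|Q|$. By the Schwarz-Pick lemma, it is a strict contraction in the hyperbolic metric, uniformly for bounded $Q$. Its fixed point gives the periodic Weyl function $\Gamma_*$. The complex derivative of $\Theta_Q$ there is $\exp(-2\int_0^Lm\,dx)$. Since $\int_0^Lv\,dx=0$ on a closed path, we get
\[
J(\Gamma_*):=\big|\det\big(D\Theta_Q(\Gamma_*(0))-\mathrm{Id}\big)\big|
=\Big|1-\exp\Big(-\int_0^L\Big(y-\frac{2i\eta}y\Big)dx\Big)\Big|^2>0 .
\]

Let $G$ be a bounded continuous function on $C([0,L];\R^2)$ with bounded support. We integrate first in $\Gamma(0)$, with $Q$ fixed, to obtain
\begin{equation}\label{loop}
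\lim_{\dl\to0}\frac1{\pi\dl^2}\int G(\Gamma)\,\mathbf 1_{\{|\Gamma(L)-\Gamma(0)|<\dl\}}\,d\mathbb M
=\E\Big[G(\Gamma_*)\frac{\varrho(\Gamma_*(0))}{J(\Gamma_*)}\Big].
\end{equation}
To justify dominated convergence, note that $Q$ is bounded on the support of $G$ by \eqref{uv}. The contraction property then restricts $\Gamma(0)$ to a ball of radius $C_G\dl$ about $\Gamma_*(0)$.

By Step 1, the left-hand side of \eqref{loop} is unchanged when $G$ is replaced by $G\circ\mathcal R$. The weight $\varrho(\Gamma(0))/J(\Gamma)$ is positive and invariant under $\mathcal R$ on closed paths. Hence, the law of $\Gamma_*$ is invariant under $\mathcal R$.
\end{proof}

\begin{corollary}\label{COR:B}
Let $q$ be a white noise solution of period $L$, and define $\B_zq$ by \eqref{Bz}, using the continuous function $m_z(t,x)$. Then, $\B_zq$ is a white noise solution of period $L$.
\end{corollary}

\begin{proof}
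The path $\B_zq$ is continuous in $\W$, and its marginals are $\mu_L$ by Proposition \ref{PROP:Burke}. Lemma \ref{LEM:back} with $(a,b)=(\cj{m_z},m_w)$ gives $\M_w(n_w)=0$ for all $w\in\C_+$.

Let $w\ne z$. Almost surely, $q(t)\in\W_0$ for all rational $t$. For such $t$, Lemmas \ref{LEM:Weyl} and \ref{LEM:loc} bound $\wt m_w$, locally uniformly in $(t,x)$. By \eqref{two} and continuity, $|n_z-n_w|$ is then locally bounded below on $\R_+\times\R$. Thus, $\wt m_w$ is continuous and solves the Riccati equation for $\B_zq$ at all times. It takes values in $\C_-$ by Lemma \ref{LEM:loc}. Lemma \ref{LEM:back} with $(a,b)=(n_z,n_w)$ gives $\M_w(\wt m_w)=0$. The case $w=z$ follows from Lemma \ref{LEM:closed}.
\end{proof}

\section{Uniqueness argument}\label{SEC:4}

In this section, we prove Proposition \ref{PROP:uniq}. Given $h>0$, define $R>0$, $\kappa\in\C_-$, $z\in\C_+$, and $\varsigma>0$ by
\[
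\kappa=Re^{-i\pi/12},\qquad h=\tfrac16\Re(\kappa^{-3})\sim R^{-3},\qquad z=-\kappa^2,\qquad\varsigma=2\Re(\kappa^{-1}).
\]
We then set
\begin{equation}\label{Th}
\TT_hq=(\B_zq)(\,\cdot+\varsigma).
\end{equation}
By Section \ref{SEC:3}, $\TT_h$ preserves $\mu_L$ and the class of white noise solutions. Fix $w\in\C_+$ and $\varphi\in C_c^\infty(\R)$, and write
\[
\mathcal K(b)=-b'''+(2b^3+6wb)',\qquad F(q)=\int\varphi\,m_w\,dx,\qquad \dot F(q)=\int\varphi\,\mathcal K(m_w)\,dx .
\]
In the last integral, all derivatives are put on $\varphi$.

\begin{lemma}\label{LEM:step}
As $h\to0$, we have $\|F\circ\TT_h-F-h\dot F\|_{L^1(\mu_L)}\lesssim h^{13/12}$.
\end{lemma}

\begin{proof}
Let $I$ be a bounded open interval containing the support of $\varphi$. By \eqref{mom} and Lemma \ref{LEM:large} below, we have
\begin{equation}\label{good}
|m_z-\kappa|\lesssim R^{-\frac13}\qquad\text{and}\qquad|m_w|\le R^{\frac1{100}}\qquad\text{on }I,
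\end{equation}
outside an event of probability $O(R^{-10})$. That event contributes $O(R^{-5})$, since $F\circ\TT_h$, $F$, and $\dot F$ are bounded in $L^2(\mu_L)$. We thus assume \eqref{good}. We write $f\approx g$ if $\int\chi(f-g)dx=O(R^{-13/4})$ for all $\chi\in C_c^\infty(I)$, with a constant controlled by finitely many derivatives of $\chi$.

We first expand one step \eqref{btilde}. Let $\kappa_1\in\{\kappa,\cj\kappa\}$, and let $a,b$ satisfy \eqref{ab} on $I$ with parameters $-\kappa_1^2$ and $w$. Suppose that
\begin{equation}\label{hyp}
a=\kappa_1+O(R^{-\frac13}),\qquad b=O(R^{\frac1{100}}).
\end{equation}
Let $k=\sqrt{\kappa_1^2+w}=\kappa_1+O(R^{-1})$, and write $a-b=ke^{-\vartheta}$ with $\vartheta$ small. Then, $k\vartheta=b+O(R^{-1/3})$, while \eqref{ab} and \eqref{btilde} become
\[
\vartheta'+2k\sinh\vartheta=2b,\qquad\wt b=b-\vartheta' .
\]
Expanding $\sinh\vartheta$, we obtain
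\begin{equation}\label{near}
\wt b=b+O(R^{-\frac13})
\end{equation}
and $(2k+\dx)\vartheta=2b-\frac1{3k^2}b^3+O(R^{-9/4})$. The latter gives
\[
\Big(1+\frac{\dx}{2k}\Big)\wt b\approx\Big(1-\frac{\dx}{2k}\Big)b+\frac{(b^3)'}{6k^3}.
\]
We apply $\sum_{n=0}^3(-\dx/2k)^n$ to both sides and find
\[
\wt b\approx b-\frac{b'}k+\frac{b''}{2k^2}-\frac{b'''}{4k^3}+\frac{(b^3)'}{6k^3}.
\]
Since $k^{-1}=\kappa_1^{-1}-\frac w2\kappa_1^{-3}+O(R^{-5})$, this is the same as
\begin{equation}\label{one}
\wt b\approx\mathcal E_{1/\kappa_1}b+\frac{\mathcal K(b)}{12\kappa_1^3},\qquad\text{where}\quad\mathcal E_s=\sum_{n=0}^3\frac{(-s\dx)^n}{n!}.
\end{equation}

The pair $(\cj{m_z},m_w)$ satisfies \eqref{hyp} with $\kappa_1=\cj\kappa$. Hence, $n_w=m_w+O(R^{-1/3})$ by \eqref{near}. Moreover, $\eta=-2\Re\kappa\,\Im\kappa$ gives $y=2\Re\kappa+O(R^{-1/3})$, so that $n_z=\kappa+O(R^{-1/3})$. Thus, $(n_z,n_w)$ satisfies \eqref{hyp} with $\kappa_1=\kappa$. Using \eqref{one} twice, we obtain
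\[
\wt m_w\approx\mathcal E_\varsigma m_w+h\,\mathcal K(m_w).
\]
By Lemma \ref{LEM:Weyl}, $F(\TT_hq)=\int\varphi(x-\varsigma)\wt m_w(x)dx$ almost surely. Taylor's formula for $\varphi$ now gives $F(\TT_hq)=F(q)+h\dot F(q)+O(R^{-13/4})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:uniq}]
For any white noise solution, \eqref{sol} and Lemma \ref{LEM:Hol} give
\[
F(q(s+h))-F(q(s))=\int_s^{s+h}\dot F(q(s'))\,ds'=h\dot F(q(s))+\OO(h^{\frac87}).
\]
Together with Lemma \ref{LEM:step}, this yields
\begin{equation}\label{onestep}
\E\big|F(q(s+h))-F(\TT_hq(s))\big|\le Ch^{\frac{13}{12}},
\end{equation}
where $C$ depends neither on $s$ nor on the solution.

Let $h=t/n$. Each $\TT_h^iq$ is a white noise solution. We apply \eqref{onestep} to it at the time $s=t-(i+1)h$ and sum over $0\le i<n$. The sum telescopes, and we obtain
\begin{equation}\label{tele}
\E\big|F(q(t))-F(\TT_h^nq(0))\big|\le Cth^{\frac1{12}}\longrightarrow0 .
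\end{equation}
Both marginals of the pair $(q(t),\TT_h^nq(0))$ are $\mu_L$. These pairs are therefore tight, and all limit points are carried by $\W_0^2$, where $F$ is continuous. By \eqref{tele}, applied to a countable dense family of $\varphi$, the two components of a limit point have the same Weyl function $m_w$. By \eqref{Ric}, they are equal. This proves the convergence in probability.
\end{proof}

\section{Probabilistic uniform bounds for the chain}\label{SEC:5}

We now work in the setting of Theorem \ref{THM:2}. Replacing $(r,p)$, $V$, and $\theta$ by $\gamma(r,p)$, $\gamma^2V(\cdot/\gamma)$, and $\gamma^2\theta$, we may assume that $\gamma=1$ and $\theta=\frac12\eps^3$. Then,
\[
V'(r)=1-e^{-r}+\rho(r),\qquad\rho(r)=O(|r|^3)\quad\text{as }r\to0 .
\]
We extend all sequences periodically to $\Z$ and set $A_j=e^{-r_j}$ and $\rho_j=\rho(r_j)$. From now on, the $L^k(\Omega)$-bound in the notation $\OO$ is required for $\eps\le\eps_k$. By invariance of \eqref{Gibbs}, the bounds below are uniform in $j$ and $\tau$. Laplace's method with \eqref{V} gives
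\begin{equation}\label{Lap}
\begin{gathered}
p_j,\,r_j=\OO(\eps^{\frac32}),\qquad e^{|r_j|}=\OO(1),\qquad\rho_j=\OO(\eps^{\frac92}),\\
\E r_j=O(\eps^3),\qquad\E r_j^2=\theta(1+o(1)).
\end{gathered}
\end{equation}

\subsection{The discrete Weyl function}

Fix $z\in\C_+$, and consider the substitution of Kac and van Moerbeke \cite{KvM}:
\begin{equation}\label{XY}
X_jY_j=A_j,\qquad X_j+Y_{j-1}=2-\eps^2z-p_j .
\end{equation}
The resulting map $X_{j-1}\mapsto X_j$ sends $\C_-$ into $\{\Im X\le-\eps^2\eta\}$. Two consecutive steps send $\C_-$ into a compact subset of $\C_-$. There is thus a unique $N$-periodic solution with $X_j\in\C_-$. With $\nu_j=Y_j/X_j$, its multiplier $\prod_{j=1}^N\nu_j$ has modulus less than one. In particular, this solution depends smoothly on $(r,p)$.

\begin{lemma}\label{LEM:X}
We have
\begin{equation}\label{Xb}
X_j=1+\OO(\eps),\qquad(\Im X_j)^{-1}=\OO(\eps^{-1}),
\end{equation}
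and, for $i\le j$,
\begin{equation}\label{decay}
\prod_{i\le l<j}\nu_l=\OO\big((1+\eps(j-i))^{-2}\big).
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{Xb} is a discrete version of Lemma \ref{LEM:loc} and is proved in Appendix \ref{SEC:A}. Set $I_j=-\Im X_j$. From \eqref{XY}, we have
\begin{equation}\label{Ij}
I_{l+1}=\eps^2\eta+|\nu_l|I_l .
\end{equation}
Hence, for $n=j-i\ge1$,
\[
\prod_{i\le l<j}|\nu_l|=\frac{I_j}{I_i}\prod_{i<l\le j}\Big(1-\frac{\eps^2\eta}{I_l}\Big)
\le\frac{I_j}{I_i}\exp\bigg(-\frac{\eps^2\eta\,n^2}{\sum_{i<l\le j}I_l}\bigg),
\]
where we used the Cauchy-Schwarz inequality. By \eqref{Xb}, we have $I_j/I_i=\OO(1)$ and $\sum I_l=\OO(\eps n)$. Then, \eqref{decay} follows from $e^{-s}\lesssim\min(1,s^{-2})$.
\end{proof}

Using the principal branch, we define
\[
m_j=\alpha_j+i\beta_j=\eps^{-1}\log X_j .
\]
We have $|X_j|\ge\eps^2\eta$, and the event $|X_j-1|>\frac12$ has probability smaller than any power of $\eps$. Thus, $m_j$, $\beta_j^{-1}$, and $X_j^{-1}$ are $\OO(1)$, and Taylor expansions about $X_j=1$ are valid in the sense of $\OO$. From \eqref{XY}, we have
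\[
X_{j+1}-X_j=-\eps^2z-p_{j+1}+\frac{1-A_j}{X_j}-\frac{(X_j-1)^2}{X_j}.
\]
Together with \eqref{Lap}, this gives the discrete Riccati equation:
\begin{equation}\label{dRic}
m_{j+1}-m_j=\eps^{-1}(r_j-p_{j+1})-\eps(z+m_j^2)+\OO(\eps^{\frac32}).
\end{equation}
In particular, $m_{j+1}-m_j=\OO(\eps^{1/2})$, while $\beta_{j+1}-\beta_j=\OO(\eps)$.

\subsection{An approximate conservation law}

The next lemma controls the non-integrable part of the force.

\begin{lemma}\label{LEM:evol}
Along the flow \eqref{FPU}, we have
\[
\frac d{d\tau}\log X_j=Y_j-Y_{j-1}+\OO(\eps^{\frac92}).
\]
\end{lemma}

\begin{proof}
Let $\zeta_j=\frac d{d\tau}\log X_j-(Y_j-Y_{j-1})$. By \eqref{XY} and the equation for $r_j$,
\[
\frac d{d\tau}\log Y_j=X_{j+1}-X_j-\zeta_j .
\]
We differentiate the second relation in \eqref{XY} and use the equation for $p_j$. The terms $A_j-A_{j-1}$ cancel, and we are left with
\[
X_j\zeta_j-Y_{j-1}\zeta_{j-1}=\rho_{j-1}-\rho_j .
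\]
Thus, $\omega_j=X_j\zeta_j+\rho_j$ satisfies $\omega_{j+1}=\nu_j\omega_j+(1-\nu_j)\rho_j$. The periodic solution of this recursion is
\[
\omega_j=\sum_{i<j}(1-\nu_i)\rho_i\prod_{i<l<j}\nu_l .
\]
Since $(1-\nu_i)\rho_i=\OO(\eps^{11/2})$, it follows from \eqref{decay} that $\omega_j=\OO(\eps^{9/2})$. The same bound then holds for $\zeta_j$.
\end{proof}

Let $x_j=\eps(j-\tau)$. Let $m^\eps(t,\cdot)=\alpha^\eps+i\beta^\eps$ be the piecewise linear function with the value $m_j(\tau)$ at $x_j$. On $[x_j,x_{j+1})$, we have $q_+^\eps=\eps^{-2}(r_j-p_{j+1})$, and we set
\[
f^\eps=\eps^{-2}(r_j+p_{j+1}).
\]
This is the left-moving wave, seen from the right-moving frame.

\begin{proposition}\label{PROP:app}
We have
\begin{equation}\label{app1}
\dx m^\eps+(m^\eps)^2+z=q_+^\eps+\OO(\eps^{\frac12}).
\end{equation}
Moreover, for $s,t$ in a fixed bounded interval and smooth $\varphi$ supported in a fixed bounded interval,
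\begin{equation}\label{app2}
\begin{split}
\int\varphi\,\big(\beta^\eps(t)-\beta^\eps(s)\big)dx
&=\int_s^t\!\!\int\Big(-2\varphi'''\beta^\eps+4\varphi'\Im\big((m^\eps)^3\big)-6\varphi'\beta^\eps(q_+^\eps+f^\eps)\Big)dx\,dt'\\
&\quad+\OO\big(\eps^{\frac12}\|\varphi\|_{C^5}\big).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
The first claim is \eqref{dRic}. Set $H_j=-\eps^{-1}\Im Y_j-\frac12\eps\eta$. By Lemma \ref{LEM:evol},
\begin{equation}\label{cons}
\frac{d\beta_j}{d\tau}=-(H_j-H_{j-1})+\OO(\eps^{\frac72}).
\end{equation}
The two relations in \eqref{XY} give, respectively,
\[
H_j=\eps^{-1}|Y_j|\sin(\eps\beta_j)-\tfrac12\eps\eta,\qquad
H_{j-1}=\eps^{-1}|X_j|\sin(\eps\beta_j)+\tfrac12\eps\eta .
\]
Since $|X_j|=e^{\eps\alpha_j}$ and $|Y_j|=e^{-r_j-\eps\alpha_j}$, we have $H_j=\OO(1)$ and
\begin{equation}\label{Hbar}
\frac{H_j+H_{j-1}}2=\beta_j-\frac12r_j\beta_j+\frac{\eps^2}6\Im(m_j^3)+\OO(\eps^{\frac52}).
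\end{equation}

We may assume that $\|\varphi\|_{C^5}=1$. With $\chi=\varphi'-\frac{\eps^2}{12}\varphi'''$, Taylor's formula gives
\[
\varphi(x_{j+1})-\varphi(x_j)=\frac\eps2\big(\chi(x_j)+\chi(x_{j+1})\big)+O(\eps^5).
\]
Summing \eqref{cons} by parts and using $dx_j/d\tau=-\eps$, we obtain
\[
\frac d{d\tau}\,\eps\sum_{j\in\Z}\varphi(x_j)\beta_j
=\eps^2\sum_{j\in\Z}\Big(\chi(x_j)\frac{H_j+H_{j-1}}2-\varphi'(x_j)\beta_j\Big)+\OO(\eps^{\frac72}).
\]
We insert \eqref{Hbar} and multiply by $d\tau/dt=24\eps^{-3}$. The right-hand side becomes
\[
\eps\sum_{j\in\Z}\Big(-2\varphi'''(x_j)\beta_j+4\varphi'(x_j)\Im(m_j^3)-12\varphi'(x_j)\beta_j\,\eps^{-2}r_j\Big)+\OO(\eps^{\frac12}).
\]
On $[x_j,x_{j+1})$, we have $2\eps^{-2}r_j=q_+^\eps+f^\eps=\OO(\eps^{-1/2})$, $\beta^\eps=\beta_j+\OO(\eps)$, and $m^\eps=m_j+\OO(\eps^{1/2})$. Replacing the sums by integrals thus costs $\OO(\eps^{1/2})$, and \eqref{app2} follows.
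\end{proof}

\section{Approximation argument}\label{SEC:6}

In this section, we complete the proofs of the results stated in the introduction.

\begin{proposition}\label{PROP:lim}
The laws of $(q_+^\eps,q_-^\eps)$ are tight in $C(\R_+;\W)^2$ as $\eps\to0$. If $(q_+,q_-)$ is a limit point, then $(\xi_+,\xi_-):=(q_+(0),q_-(0))$ has law $\mu_L\otimes\mu_L$, and
\[
q_\pm\big(t,x-6\langle\xi_\mp\rangle t\big)
\]
are white noise solutions of period $L$.
\end{proposition}

\begin{proof}
The map $(r_j,p_j)\mapsto(r_{-j-1},-p_{-j})$ preserves \eqref{FPU} and \eqref{Gibbs}, and it exchanges $q_+^\eps$ and $q_-^\eps$. We may thus focus on $q_+^\eps$. Let
\[
c^\eps=\frac1{\eps^2N}\sum_{j=1}^N(r_j+p_j).
\]
This conserved quantity is the mean of $f^\eps(t)$ and of $q_-^\eps(0)$. It tends to $0$ in $L^2(\Omega)$ if $L=\infty$.

By \eqref{Lap} and Donsker's theorem, the partial sums of $\eps^{-1}r_j$ and $\eps^{-1}p_j$ converge, within one period, to independent Brownian motions of variance $\frac12$. Hence, the law of $(q_+^\eps(0),q_-^\eps(0))$ converges to $\mu_L\otimes\mu_L$. By invariance of \eqref{Gibbs} under the flow and under lattice shifts, we also have
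\begin{equation}\label{marg}
(q_+^\eps(t),c^\eps)\longrightarrow(\xi_+,\langle\xi_-\rangle)\quad\text{in law, for each }t\ge0 .
\end{equation}

\medskip\noi
$\bullet$ {\bf Step 1:} \emph{Tightness.}
We work on a bounded set of $(t,x)$. Let $Q^\eps(t,x)=\int_0^xq_+^\eps$. By \eqref{Lap} and independence, the spatial increments of $Q^\eps$ and of $\int_0^xf^\eps$ are $\OO(|x-x'|^{1/2})$. By \eqref{app1}, so are those of $m^\eps$, and
\begin{equation}\label{dbeta}
\dx\beta^\eps=-\eta-2\alpha^\eps\beta^\eps+\OO(\eps^{\frac12})=\OO(1).
\end{equation}
Let $\Delta=|t-s|+\eps^{1/2}$. We integrate by parts in the term of \eqref{app2} containing $q_+^\eps+f^\eps$. This shows that the increment of $\int\varphi\beta^\eps dx$ between the times $s$ and $t$ is $\OO(\Delta\|\varphi\|_{C^5})$. By \eqref{dbeta}, the increment of $\int\varphi\alpha^\eps\beta^\eps dx$ is $\OO(\Delta\|\varphi\|_{C^6})$.

We take for $\varphi$ a mollifier at scale $\dl=\Delta^{2/15}$. The pointwise time increments of $\beta^\eps$ and $\alpha^\eps\beta^\eps$ are then $\OO(\dl^{1/2}+\Delta\dl^{-7})=\OO(\Delta^{1/15})$. Since $1/\beta^\eps=\OO(1)$, the same bound holds for $m^\eps$, and by \eqref{app1} for $Q^\eps$.

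On the other hand, \eqref{FPU} and Lemma \ref{LEM:evol} give the crude bound $\dt Q^\eps,\dt m^\eps=\OO(\eps^{-4})$. We use this bound when $|t-s|\le\eps^8$, and the previous one otherwise. In both cases, the time increments are $\OO(|t-s|^{1/240})$. By Kolmogorov's criterion, $(Q^\eps,m^\eps)$ is tight for locally uniform convergence in $(t,x)$.

\medskip\noi
$\bullet$ {\bf Step 2:} \emph{The opposite wave averages out.}
We claim that
\begin{equation}\label{avg}
\iint\phi\,(f^\eps-c^\eps)\,dx\,dt\longrightarrow0\quad\text{in }L^2(\Omega)
\end{equation}
for every $\phi\in C_c^\infty((0,\infty)\times\R)$. By \eqref{FPU}, summation by parts, and $V'(r_j)=r_j+\OO(\eps^3)$, we have
\[
\frac d{d\tau}\sum_{j\in\Z}\phi(t,x_j)(r_j+p_{j+1})=-2\eps^2\int\dx\phi\,f^\eps\,dx+\OO(\eps^{\frac52}).
\]
Integration in $t$ gives $\iint\dx\phi\,f^\e=\OO(\eps^{1/2})$, where $f^\e:=f^\eps$. Thus, \eqref{avg} holds for test functions which are derivatives in $x$.

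For general $\phi$, fix $\chi\in C_c^\infty(\R)$ of integral one, let $\chi_\ell=\ell^{-1}\chi(\cdot/\ell)$, and write
\[
\phi(t,x)=\chi_\ell(x)\int\phi(t,x')dx'+\dx\phi_1(t,x),\qquad\phi_1\in C_c^\infty .
\]
The function $\int_0^x(f^\eps-c^\eps)$ is a periodic random walk bridge, whose $L^2(\Omega)$-norm is $O(|x|^{1/2})$ for all $x$. After an integration by parts, the term with $\chi_\ell$ therefore contributes $O(\ell^{-1/2})$, uniformly in $\eps$. Letting $\eps\to0$ and then $\ell\to\infty$ proves \eqref{avg}.

\medskip\noi
$\bullet$ {\bf Step 3:} \emph{Passage to the limit.}
Fix a limit point $(q_+,q_-)$ and $z\in\C_+$. By Step 1 and Skorokhod's theorem, we may realize a subsequence of the chains on one probability space in such a way that, almost surely,
\[
q_\pm^\eps\to q_\pm,\qquad m^\eps\to m=\alpha+i\beta\ \text{ locally uniformly},\qquad c^\eps\to c:=\langle\xi_-\rangle .
\]
By \eqref{app1} and Lemma \ref{LEM:loc}, $m$ solves \eqref{Ric} with the potential $q_+$ and takes values in $\C_-$.

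Let $I$ be a bounded open interval containing the support of $\varphi$, and let
\[
\mathcal H=L^2\big(\Omega\times[0,t];H_0^1(I)\big).
\]
By \eqref{dbeta} and the moment bounds, $\varphi'\beta^\eps\to\varphi'\beta$ strongly in $\mathcal H$. Similarly, $q_+^\eps\to q_+$ strongly in the dual space $\mathcal H^*$. The sequence $f^\eps$ is bounded in $\mathcal H^*$, and converges weakly to $c$ by \eqref{avg}. We may therefore pass to the limit in \eqref{app2}, after multiplying by any bounded random variable and taking expectations. We obtain, almost surely,
\[
\dt\beta=2\beta'''-4(\Im m^3)'+6(q_+\beta)'+6c\beta' .
\]
Since $q_+=\alpha'+\lambda+\alpha^2-\beta^2$, it follows from \eqref{beta} that
\[
q_+\beta=-\tfrac12\beta''+\Im(m^3+zm).
\]
Hence, $\Im\M_z(m)=6c\beta'$. The function $a(t,x)=m(t,x-6ct)$ thus satisfies $\M_z(a)=\M_{\cj z}(\cj a)$. Lemma \ref{LEM:back} with $b=\cj a$ and $w=\cj z$ now gives $\M_z(a)=0$.

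This shows that $q_+(t,x-6ct)$ almost surely satisfies \eqref{sol} for the given $z$. We apply this to a countable dense set of $z$ and use Lemma \ref{LEM:closed} to conclude that it is a Miura solution. By \eqref{marg}, $q_+(t)$ has law $\mu_L$ and is independent of $c$. Its translate by $6ct$ therefore also has law $\mu_L$.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{THM:1}\,\textup{(i)}, Theorem \ref{THM:2}, and Corollary \ref{COR:1}]
Proposition \ref{PROP:lim} provides a white noise solution for each $L$. By Proposition \ref{PROP:uniq}, the limit
\[
\Phi_t:=\lim_{n\to\infty}(\TT_{t/n})^n,\qquad t>0,
\]
exists in $\mu_L$-measure, and every white noise solution satisfies $q(t)=\Phi_t(q(0))$. With $\Phi_0=\mathrm{Id}$, this proves Theorem \ref{THM:1}\,(i). All limit points in Proposition \ref{PROP:lim} are then given by \eqref{limit}, which proves Theorem \ref{THM:2}.

In the setting of Corollary \ref{COR:1}, the Cauchy-Schwarz inequality shows that the laws of $(q_+^\eps,q_-^\eps)$ are tight, and that each limit point is absolutely continuous with respect to the limit in Theorem \ref{THM:2}. Hence, \eqref{limit} holds almost surely with $\xi_\pm=q_\pm(0)$. This determines the limit.
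\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}\,\textup{(ii)} and \textup{(iii)}]
(ii) Let $m=m_z$ for a fixed $z$, and let the subscript $\dl$ denote spatial mollification. By Lemma \ref{LEM:Hol}, we have $m_\dl'=\OO(\dl^{-1/2})$ and $(m^k)_\dl-m_\dl^k=\OO(\dl)$ for $k=2,3$. Thus, $\widehat q=m_\dl'+m_\dl^2+z$ satisfies
\[
\widehat q=q_\dl+\OO(\dl),\qquad\widehat q^{\,2}=q_\dl^2+\OO(\dl^{\frac12}).
\]
By \eqref{Miura} and $\M_z(m)=0$,
\[
\dt\widehat q+\dx^3\widehat q-3\dx(\widehat q^{\,2})=2(\dx+2m_\dl)\dx\big((m^3)_\dl-m_\dl^3\big).
\]
When tested against a smooth function, the right-hand side is $\OO(\dl^{1/2})$. This proves (ii).

\medskip\noi
(iii) Let $L<\infty$. We use two known results. First, the solution map of \eqref{KdV} for smooth periodic data extends continuously from $H^{-2/3}(\R/L\Z)$ to $C([0,T];H^{-2/3}(\R/L\Z))$ for every $T>0$ \cite{KT}. Second, this flow preserves $\mu_L$ \cite{QV,Oh,KMV}; the Galilean transformation reduces this statement to the mean-zero case.

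For a smooth periodic solution, \eqref{Miura} shows that $\M_z(m_z)$ is a periodic solution of $f'=-2m_zf$. Since $\Re\int_0^Lm_z\,dx>0$ by \eqref{beta}, we get $\M_z(m_z)=0$.

For $q\in H^{-2/3}(\R/L\Z)$, write $q=\langle q\rangle+P'$ with a mean-zero $P\in H^{1/3}\subset L^6$. The Riccati equation for $m-P$ has coefficients in $L^1$ which depend continuously on $q$. By \eqref{Wr}, its period map is a M\"obius map sending $\cj{\C_-}\cup\{\infty\}$ into $\C_-$. The fixed point in $\C_-$ is therefore unique and continuous in $q$. Hence, $q\mapsto m_z$ is continuous from $H^{-2/3}$ to $L^6$, and the identity $\M_z(m_z)=0$ extends to all solutions in $H^{-2/3}$.

For white noise data, the proof of Lemma \ref{LEM:Hol} now applies. By Kolmogorov's criterion, $m_z$ is almost surely continuous in $(t,x)$, and so is $Q$ by \eqref{Ric}. In view of Lemma \ref{LEM:closed}, the Kappeler-Topalov solution is a white noise solution.

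Finally, Lemma \ref{LEM:Hol} and \eqref{Ric} show that these solutions are tight in $C(\R_+;\W)$ as $L\to\infty$. By Lemma \ref{LEM:closed}, each limit point is a white noise solution of period $\infty$. Its law is unique by part (i).
\end{proof}

\appendix

\section{Pathwise bounds on the Weyl functions}\label{SEC:A}

In this appendix, we prove Lemma \ref{LEM:loc}, its discrete version \eqref{Xb}, and the high energy estimate used in Section \ref{SEC:4}.

\begin{proof}[Proof of Lemma \ref{LEM:loc}]
We may assume that $x=0$. Let $K=1+\osc_{[-\ell_0,0]}Q$ and $\ell=c/K$, where $c\le\ell_0$ is small, depending on $|z|$. Set $\psi(x)=\exp\int_0^xm$ and
\[
M=\sup_{[-\ell,0]}|\psi|+\ell\sup_{[-\ell,0]}|\psi'| .
\]
For $x\in[-\ell,0]$, we have
\[
\psi'(x)-m(0)=Q(x)\psi(x)-\int_0^x(Q\psi'+z\psi).
\]
Hence, $\ell|\psi'(x)-m(0)|\le\dl M$ with $\dl=c+|z|c^2$, and thus $|\psi(x)-1-m(0)x|\le\dl M$. For small $c$, these bounds give $M\lesssim1+\ell|m(0)|$. Since
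\[
\int_{-\ell}^0|1+m(0)x|^2dx\sim\ell\big(1+\ell^2|m(0)|^2\big),
\]
the same lower bound holds for $\int_{-\ell}^0|\psi|^2$ when $c$ is small. By \eqref{Wr}, we conclude that
\[
|m(0)|\ge-\Im m(0)\gtrsim\eta\ell\big(1+\ell^2|m(0)|^2\big).
\]
Therefore, $|m(0)|\lesssim\ell^{-3}$ and $|\Im m(0)|\gtrsim\ell$.
\end{proof}

\begin{proof}[Proof of \eqref{Xb}]
We may assume that $j=0$. Let $K\ge1$ be the smallest number such that the sums of $p_l$, of $r_l$, and of $1-A_l$ over every subinterval of $[-\eps^{-1},0]$ are at most $\eps K$ in modulus. This interval meets a bounded number of periods. By \eqref{Lap} and the Burkholder-Davis-Gundy inequality, we have $K=\OO(1)$. It thus suffices to show that
\begin{equation}\label{goal}
|X_0-1|\lesssim\eps K^3,\qquad I_0=-\Im X_0\gtrsim\eps K^{-1}.
\end{equation}
Let $n=\lfloor c/(\eps K)\rfloor$ for a small $c>0$. If $n=0$, then $\eps^{-1}\lesssim K$, and \eqref{goal} follows from \eqref{XY} and $|X_l|\ge I_l\ge\eps^2\eta$.

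Suppose that $n\ge1$. Define $P_0=1$, $P_{l+1}=X_lP_l$, and $D_l=P_{l+1}-P_l$. By \eqref{XY},
\[
D_l-D_{l-1}=-(\eps^2z+p_l)P_l+(1-A_{l-1})P_{l-1}.
\]
Let $M=\max|P_i|+n\max|D_i|$, where $-n\le i\le0$. Summation by parts gives $n|D_i-D_0|\le\dl M$ with $\dl=2c+|z|c^2$. Hence, $|P_i-1-iD_0|\le\dl M$. As in the previous proof, we obtain
\[
\sum_{i=-n}^0|P_i|^2\gtrsim n\big(1+n^2|D_0|^2\big).
\]
Moreover, $\prod_{i\le l<0}|\nu_l|=|P_i|^2\prod_{i\le l<0}A_l\ge e^{-c}|P_i|^2$. Iterating \eqref{Ij}, we find
\[
|D_0|\ge I_0\gtrsim\eps^2n\big(1+n^2|D_0|^2\big).
\]
Since $D_0=X_0-1$ and $n\sim(\eps K)^{-1}$, this proves \eqref{goal}.
\end{proof}

\begin{lemma}\label{LEM:large}
Let $\kappa=Re^{-i\pi/12}$ and $z=-\kappa^2$, and let $I$ be a bounded interval. As $R\to\infty$, we have $\sup_I|m_z-\kappa|\lesssim R^{-1/3}$, outside an event whose $\mu_L$-probability is smaller than any power of $R^{-1}$.
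\end{lemma}

\begin{proof}
Let $x_0=\inf I-1$ and $I^*=[x_0,\sup I]$. Outside such an event, we have
\[
|Q(x)-Q(x')|\le R^{-\frac13}(1+R|x-x'|),\qquad x,x'\in I^* .
\]
An integration by parts then gives $\int_{x_0}^xe^{-2\kappa(x-x')}dQ(x')=O(R^{-1/3})$. Let $m^0$ solve \eqref{Ric} with $m^0(x_0)=\kappa$. The difference $g=m^0-\kappa$ satisfies
\[
g(x)=\int_{x_0}^xe^{-2\kappa(x-x')}\big(dQ(x')-g(x')^2dx'\big).
\]
By a continuity argument, $g=O(R^{-1/3})$ on $I^*$.

If $m_z\not\equiv m^0$, then $v=(m_z-m^0)^{-1}$ solves $v'=2m^0v+1$. For $x\in I$, we thus have
\[
v(x)\exp\Big(-2\int_{x_0}^xm^0\Big)=v(x_0)+\frac{1+o(1)}{2\kappa}
=\frac1{2\kappa}\Big(\frac{m_z(x_0)+\kappa}{m_z(x_0)-\kappa}+o(1)\Big).
\]
Since $m_z(x_0)\in\C_-$, we have $|m_z(x_0)+\kappa|\ge|\Im\kappa|\gtrsim R$. The last quotient is therefore bounded away from $0$. Hence, $|m_z-m^0|\lesssim Re^{-R}$ on $I$.
\end{proof}

\end{document}
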